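\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\ud}{\,\mathrm d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}

\title{Dirichlet processes, stochastic Euler equations and prescribed energy:\\ the critical exponent is $1/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

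\begin{document}
\maketitle

\begin{abstract}
For every $\alpha<1/3$, any smooth positive function of time is the kinetic energy of a $C^\alpha$ Euler flow. We determine what becomes of this theorem under additive noise, on the torus of any dimension $d\ge2$. Solutions of class $C^\alpha$ whose energy is prescribed, or merely deterministic, or non-increasing, exist if and only if $\alpha<1/5$. Above this exponent the energy is a Dirichlet process whose martingale part is the one given by It\^o's formula, although the formula itself may fail.

More generally, for every $\alpha<1/3$ we describe the possible defects in the It\^o energy balance. They are always H\"older continuous of order $2\alpha/(1-\alpha)$. Conversely, every adapted process starting from zero with a larger H\"older exponent occurs, up to a stopping time. The noise is only required to be $C^{2/3}$ in space.
\end{abstract}

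\medskip
{\bf 2020 AMS MATH CLASSIFICATION:} 60H15, 35Q31, 35R60, 60G17.

\section{Introduction}

It\^o's formula governs the kinetic energy of smooth solutions of the stochastic Euler equations
\begin{equation}\label{SE}
\ud u+\dv(u\otimes u)\ud t+\nabla p\ud t=\ud W,\qquad \dv u=0,
\end{equation}
where $W$ is a $Q$-Wiener process. Writing $|\cdot|_2$ for the $L^2$ norm, it says that the \emph{defect}
\begin{equation}\label{defect}
D(t):=|u(t)|_2^2-|u(0)|_2^2-2\int_0^t\langle u,\ud W\rangle-t\Tr Q
\end{equation}
vanishes. For solutions which are only $\alpha$-H\"older continuous in space, with $\alpha<1/3$, this need not be true.

Without noise the energy of such solutions can be any smooth positive function. To ask whether the same holds for \eqref{SE} is to ask whether the nonlinearity can cancel, path by path, the martingale in \eqref{defect}. We answer this question for every $\alpha$. Three subjects are involved: Onsager's problem, its stochastic counterpart, and Dirichlet processes. We review them first and then describe our results. Throughout the paper
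\[
\alpha^*:=\frac{2\alpha}{1-\alpha}.
\]

\subsection*{State of the art}

\paragraph*{Onsager's problem.}
For $W=0$ the energy is conserved when $\alpha>1/3$ \cite{CET}. Building on the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS}, Isett \cite{Is18} showed that conservation fails for all $\alpha<1/3$ in dimension three. Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV} proved that in this range every smooth positive energy profile is attained. The two-dimensional case is due to Giri and Radu \cite{GR}; see \cite{DLY} for dissipative solutions.

The energy of a $C^\alpha$ Euler flow is always $\alpha^*$-H\"older continuous in time \cite{Is13}. Conversely, positive profiles with a larger exponent are attained. This was proved by Isett and Oh \cite{IO} for $\alpha<1/5$, and by De Rosa and Tione \cite{DT} for $\alpha<1/3$.

\paragraph*{Stochastic Euler equations.}
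One has $D=0$ when $\alpha>1/3$, see \cite{GJS,LLZ}. The results below that exponent are of three kinds.
\begin{itemize}
\item[] \emph{Energy prescribed pathwise.} This was achieved, up to a stopping time, for the Navier--Stokes equations with additive noise in Sobolev spaces of small order \cite{HZZ}. It was also achieved for the Euler equations with transport noise, which produces no martingale in the energy balance, in H\"older spaces of small order \cite{HLP}.
\item[] \emph{Energy prescribed in the mean.} H\"older solutions of \eqref{SE} with exponents far from $1/3$ are constructed in \cite{LZ,Lu,KK}. There the energy, when prescribed, is the mean energy $\E|u(t)|_2^2$.
\item[] \emph{Energy inequalities.} The closest work to ours is that of L\"u, L\"u and Zhu \cite{LLZ}. For $d=3$ and $\Tr((I-\Delta)^sQ)<\infty$ with some $s>7/2$, they obtain $C^\alpha$ solutions with strictly decreasing $D$ for all $\alpha<1/3$. They point out that their energy functions must obey bounds which depend on the parameters of the scheme, so that arbitrary ones are not covered. Liu and Zhong \cite{LiZ} treat $d=2$ for a particular class of noises. For a particular class of noises which are only $C^{2/3}$ in space, Chen and Zhong \cite{CZ} obtain dissipation in the mean for $d=3$ and $\alpha<1/5$, and leave the range from $1/5$ to $1/3$ open. The local energy inequality is studied in \cite{PT}.
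\end{itemize}
To our knowledge it was not known whether the theorem of \cite{BDSV} holds for \eqref{SE}, and no obstruction below $1/3$ had been identified.

\paragraph*{Dirichlet processes.}
A real process is a \emph{Dirichlet process} if it is the sum of a continuous local martingale and a process with zero quadratic variation \cite{Fo}. A recurring fact in this theory is that the martingale term of It\^o's formula survives when the other terms have lost their meaning. This is the case for $C^1$ functions of a finite-dimensional Dirichlet process; see \cite{GoRu} for a time-dependent version. For the energy of a rough fluid, the corresponding statement turns out to be true or false according to the value of $\alpha$.

\subsection*{The contributions of the work}

Our main conclusion is Corollary \ref{cor:threshold}. For any non-zero noise and any $d\ge2$, equation \eqref{SE} has $C^\alpha$ solutions with prescribed energy if and only if $\alpha<1/5$. The same condition is necessary and sufficient for the existence of a solution whose energy is deterministic, or non-increasing. Thus the theorem of \cite{BDSV} is false under additive noise on the whole range $[1/5,1/3)$, however small the noise is. The value $1/5$ is the solution of $\alpha^*=1/2$. It also appears in \cite{BDIS,IO,CZ}, but there it is a limitation of the construction.

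The corollary follows from two theorems which together describe the defect.
\begin{itemize}
\item[(1)] By Theorem \ref{th:rigid}, $D$ is always $\alpha^*$-H\"older continuous. Hence the energy is a Dirichlet process for $\alpha>1/5$, and it obeys a law of the iterated logarithm for $\alpha\ge1/5$. The proof adapts the arguments of \cite{CET,Is13}.
\item[(2)] By Theorem \ref{th:flex}, for $\alpha<1/3$ every adapted process starting from zero with H\"older exponent larger than $\alpha^*$ is the defect of a $C^\alpha$ solution, up to a stopping time. For $\alpha<1/5$ the energy itself can be prescribed instead.
\end{itemize}
The second theorem removes the restriction on the energy functions in \cite{LLZ}, allows them to be random and rough, and holds in all dimensions. It applies to every noise of class $C^{2/3}$, and so also settles the range $[1/5,1/3)$ left open in \cite{CZ}. We do not prescribe the initial datum. We also leave aside the endpoint $\alpha=1/3$, and defects of exponent exactly $\alpha^*$.

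The convex integration scheme behind (2) is proved here in full. It follows the Newton--Nash strategy of \cite{GR}, with temporal correctors in the spirit of \cite{CL}, averages along the flow as in \cite{Is17}, and the oscillating space-time stripes of \cite{BDSV}. A separate energy corrector also appears in \cite{DLY}. In our version the correctors are explicit and depend only on the past. They require no time regularity of the stress or of the noise, so there is no gluing and no Wong--Zakai approximation.

\medskip
Section \ref{sec:prel} fixes the notation and proves three calculus lemmas. Section \ref{sec:rigid} contains the restrictions on the energy. Section \ref{sec:step}, which is deterministic, contains the iteration step. In Section \ref{sec:flex} we construct the solutions and obtain the threshold.

\section{Preliminaries and notations}\label{sec:prel}

\subsection{Basic functional analysis}

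We work on $\T^d=\mathbb R^d/\Z^d$, $d\ge2$. We write $\langle\cdot,\cdot\rangle$ for the $L^2$ product, $\|\cdot\|_0$ for the supremum norm and $\|\cdot\|_a$ for the $C^a$ norm. For time-dependent functions the last two include a supremum over time, unless the time is displayed. Matrices carry the Euclidean norm. Repeated coordinate indices are summed, $(\dv S)_i=\partial_kS_{ik}$, and $\langle S,\nabla\varphi\rangle=\int S_{ik}\partial_k\varphi_i$.

The Leray projection is denoted by $P$. For a vector field $f$ with zero mean we set
\[
\mathcal Rf:=\nabla g+(\nabla g)^{\top}-(\dv g)I,\qquad g=\Delta^{-1}f .
\]
Then $\mathcal Rf$ is symmetric and $\dv\mathcal Rf=f$. Since $\mathcal R$ has an integrable kernel, $\|\mathcal Rf\|_0\lesssim\|f\|_0$.

We denote by $f_\ell$ the spatial mollification of $f$ at scale $\ell\le1$, with a fixed even non-negative kernel supported in the unit ball, and we put $f_{\ell\ell}=(f_\ell)_\ell$. If $\omega_f$ is the spatial modulus of continuity of $f$, then for $k\ge0$
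\begin{equation}\label{moll}
\|\nabla^{k+1}f_\ell\|_0\lesssim\ell^{-k-1}\omega_f(\ell),\qquad
\|\nabla^k((fg)_\ell-f_\ell g_\ell)\|_0\lesssim\ell^{-k}\omega_f(\ell)\omega_g(\ell),
\end{equation}
see \cite{CET}. In particular $0\le|f|_2^2-|f_\ell|_2^2\lesssim\omega_f(\ell)^2$.

We also use the weak norm $|f|_*:=\sup\{\langle f,\varphi\rangle:\|\varphi\|_{2/3}\le1\}$. Mollifying the test function gives
\begin{equation}\label{star}
|f-f_\ell|_*+|f-f_{\ell\ell}|_*\lesssim\ell^{2/3}\|f\|_0,\qquad
|\dv Y|_*\lesssim\ell^{2/3}\|\dv Y\|_0+\ell^{-1/3}\|Y\|_0 .
\end{equation}

\subsection{Functions of a given frequency}

In this subsection $\varepsilon\in(0,1)$ is fixed, $\Lambda\ge1$ is a parameter and $\kappa:=\Lambda^{-\varepsilon}$.

\begin{Notation}\label{not:O}
We write $f=O(\rho)$ if, for every $k\ge0$, the spatial derivatives $\nabla^kf$ are continuous in $(t,x)$ and satisfy $\|\nabla^kf\|_0\le C_k\rho\Lambda^k$, with $C_k$ independent of $\Lambda$ and $\rho$.
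\end{Notation}

Such bounds are multiplicative. If $f=O(\rho)$ and $f\gtrsim\rho$, then $f^a=O(\rho^a)$ for every real $a$. If $\mathcal T$ is a Fourier multiplier with a smooth symbol, homogeneous of degree zero, the Schauder estimates in $C^{k+\varepsilon/2}$ give
\begin{equation}\label{CZ}
f=O(\rho)\quad\Longrightarrow\quad\mathcal Tf=O(\kappa^{-1/2}\rho).
\end{equation}

In the next two lemmas $u$ is a bounded divergence free field with $\nabla u=O(\Gamma)$, and $D_t=\partial_t+u\cdot\nabla$. We denote by $X(s;t,x)$ the position at time $s$ of the trajectory of $u$ which is at $x$ at time $t$.

\begin{Lemma}\label{lm:transport}
\begin{itemize}
\item[(i)] If $f=O(\rho)$, then $f(s,X(s;t,\cdot))=O(\rho)$ uniformly for $|t-s|\le1/\Gamma$.
\item[(ii)] Let $D_tf=Hf+g$ on $[t_0,t_0+h]$, where $h\le1/\Gamma$, $f(t_0)=0$, $H=O(\Gamma)$ is a matrix and $g=O(\rho)$. Then $f=O(h\rho)$.
\end{itemize}
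\end{Lemma}
\begin{proof}
In the variables $(\Gamma t,\Lambda x)$ the velocity is $\Lambda u/\Gamma$, and all its spatial derivatives of positive order are bounded. Both claims follow by differentiating the equations in space and using Gronwall's lemma, by induction on the number of derivatives.
\end{proof}

\begin{Lemma}\label{lm:lin}
Let $S=O(\rho)$ be a symmetric matrix field, with all spatial derivatives $C^1$ in time, and let $w=P\dv S$. Then $w=\dv Y$ with $Y=O(\kappa^{-1/2}\rho)$, and
\[
\partial_tw+P\dv(u\otimes w+w\otimes u)=P\dv(D_tS+E)
\]
for a symmetric $E=O(\kappa^{-1}\Gamma\rho)$.
\end{Lemma}
\begin{proof}
Put $\phi=\Delta^{-1}\dv\dv S$ and $B_{jk}=\Delta^{-1}(\partial_kw_j-\partial_jw_k)$. Both are $O(\kappa^{-1/2}\rho)$ by \eqref{CZ}. We have $w=\dv(S-\phi I)=\dv B$. Since $\dv u=0$ and $B$ is antisymmetric,
\begin{align*}
(u\cdot\nabla w)_i&=\dv(u\cdot\nabla S)_i-\partial_i(u\cdot\nabla\phi)+\partial_k\big(\phi\,\partial_iu_k-S_{ij}\partial_ju_k\big),\\
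(w\cdot\nabla u)_i&=\partial_k\big(B_{jk}\partial_ju_i\big).
\end{align*}
Set $\tilde E_{ik}=\phi\,\partial_iu_k-S_{ij}\partial_ju_k+B_{jk}\partial_ju_i$. Then $E=\mathcal R\dv\tilde E$ has the required properties, by \eqref{CZ} again.
\end{proof}

The last lemma is a version of the stationary phase estimate of \cite{DS}.

\begin{Lemma}\label{lm:osc}
Let $\Lambda^{1+\varepsilon}\le\lambda\le\Lambda^3$, and let $F=O(\rho)$ be a complex vector field. Let $\theta$ be a real phase, defined near the support of $F$, such that $e^{2\pi i\lambda\theta}$ is periodic, $\nu:=\nabla\theta=O(1)$ and $|\nu|\ge1/2$. Then
\[
Fe^{2\pi i\lambda\theta}=\dv Z+G,\qquad Z\text{ symmetric},\qquad\|Z\|_0+\|G\|_0\lesssim\rho/\lambda .
\]
In particular the mean of $Fe^{2\pi i\lambda\theta}$ is $\lesssim\rho/\lambda$. A finite sum of such terms which has zero mean is the divergence of a symmetric field of norm $\lesssim\rho/\lambda$.
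\end{Lemma}
\begin{proof}
The symmetric matrix
\[
Z_0=\frac1{2\pi i\lambda}\Big(\frac{F\otimes\nu+\nu\otimes F}{|\nu|^2}-\frac{(F\cdot\nu)\,\nu\otimes\nu}{|\nu|^4}\Big)
\]
is $O(\rho/\lambda)$ and satisfies $2\pi i\lambda Z_0\nu=F$. Hence
\[
Fe^{2\pi i\lambda\theta}=\dv(Z_0e^{2\pi i\lambda\theta})+F_1e^{2\pi i\lambda\theta},\qquad F_1=-\dv Z_0=O(\kappa\rho).
\]
After $\lceil3/\varepsilon\rceil$ repetitions the remainder is $\lesssim\rho/\lambda$. For the last claim, apply $\mathcal R$ to the sum of the remainders.
\end{proof}

\subsection{Probability and solutions}

We fix $T>0$ and a filtered probability space satisfying the usual conditions. The following assumption is in force throughout.

\begin{Hypothesis}\label{hyp}
$W$ is a Wiener process for the given filtration, with values in the divergence free fields of $L^2(\T^d;\mathbb R^d)$ and covariance $Q$. It satisfies $\E\|W(1)\|_{2/3}^2<\infty$.
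\end{Hypothesis}

By the theorems of Fernique and Kolmogorov, the paths of $W$ are H\"older continuous of every order less than $1/2$ for the norm $\|\cdot\|_{2/3}$. Moreover
\begin{equation}\label{Qstar}
\langle Qf,f\rangle=\E\langle W(1),f\rangle^2\lesssim|f|_*^2 .
\end{equation}

\begin{Definition}
Let $\tau\le T$ be a stopping time. A \emph{$C^\alpha$ solution} of \eqref{SE} on $[0,\tau]$ is a divergence free process $u$ with the following properties.
\begin{itemize}
\item[(i)] $u(\cdot\wedge\tau)$ is adapted and continuous with values in $C(\T^d;\mathbb R^d)$, and $\sup_{t\le\tau}\|u(t)\|_\alpha<\infty$ a.s.
\item[(ii)] A.s., for all $t\le\tau$ and all smooth divergence free $\varphi$,
\[
\langle u(t),\varphi\rangle=\langle u(0),\varphi\rangle+\int_0^t\langle u\otimes u,\nabla\varphi\rangle\ud s+\langle W(t),\varphi\rangle .
\]
\end{itemize}
Its \emph{energy} is the process $|u(t)|_2^2$.
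\end{Definition}

\section{The energy as a Dirichlet process}\label{sec:rigid}

Given a solution on $[0,\tau]$, we set
\[
\cM(t):=2\int_0^{t\wedge\tau}\langle u,\ud W\rangle,\qquad\sigma(t):=\langle Qu(t),u(t)\rangle^{1/2}.
\]

\begin{Theorem}\label{th:rigid}
Let $\alpha\in(0,1/3)$ and let $u$ be a $C^\alpha$ solution on $[0,\tau]$.
\begin{itemize}
\item[(i)] The defect $D$ belongs a.s. to $C^{\alpha^*}([0,\tau])$.
\item[(ii)] If $\alpha>1/5$, the energy is a Dirichlet process with martingale part $\cM$.
\item[(iii)] If $\alpha\ge1/5$, then a.s., for almost every $t<\tau$,
\begin{equation}\label{LIL}
\limsup_{h\downarrow0}\frac{\big|\,|u(t+h)|_2^2-|u(t)|_2^2\,\big|}{\sqrt{2h\log\log(1/h)}}=2\sigma(t).
\end{equation}
\end{itemize}
\end{Theorem}

\begin{Remark}
The only property of the noise used in the proof is $\Tr Q<\infty$.
\end{Remark}

\begin{proof}[Proof of Theorem \ref{th:rigid}]
The norm $\|\cdot\|_\alpha$ is lower semicontinuous for uniform convergence. Stopping when it exceeds a given level, we may therefore assume that $\|u(t)\|_\alpha$ is bounded by a constant on $[0,\tau]$ whenever $\tau>0$.

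We apply It\^o's formula to the semimartingale $u_\ell$ and use $\langle u_\ell\otimes u_\ell,\nabla u_\ell\rangle=0$. For $s\le t\le\tau$ this gives
\[
|u_\ell(t)|_2^2-|u_\ell(s)|_2^2=2\int_s^t\langle(u\otimes u)_\ell-u_\ell\otimes u_\ell,\nabla u_\ell\rangle\ud r+2\int_s^t\langle u_{\ell\ell},\ud W\rangle+q_\ell(t-s),
\]
with $0\le q_\ell\le\Tr Q$. By \eqref{moll},
\begin{equation}\label{Dosc}
|D(t)-D(s)|\lesssim\ell^{2\alpha}+(t-s)\ell^{3\alpha-1}+|\cM_\ell(t)-\cM_\ell(s)|,
\end{equation}
where $\cM_\ell:=\int_0^{\cdot\wedge\tau}\langle u-u_{\ell\ell},\ud W\rangle$. The bracket of $\cM_\ell$ has density $\lesssim\ell^{2\alpha}$.

Take $h=2^{-n}$ and $\ell=h^{1/(1-\alpha)}$, so that $\ell^{2\alpha}=h\ell^{3\alpha-1}=h^{\alpha^*}$. Consider the event that $\cM_\ell$ oscillates by more than $\ell^{2\alpha}$ on one of the intervals $[kh,(k+1)h]$. By the Burkholder--Davis--Gundy inequality, for every $p\ge2$ its probability is at most
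\[
C_p\,h^{-1}\big(h^{1/2}\ell^{-\alpha}\big)^p=C_p\,h^{-1}\ell^{p(1-3\alpha)/2}.
\]
This is summable in $n$ if $p$ is large. By the Borel--Cantelli lemma and \eqref{Dosc}, a.s. for all large $n$ we have $|D(t)-D(s)|\lesssim2^{-n\alpha^*}$ whenever $|t-s|\le2^{-n}$. Since $D$ is bounded, (i) follows.

If $\alpha>1/5$, then $\alpha^*>1/2$, so $D(t)+t\Tr Q$ has zero quadratic variation. This gives (ii).

If $\alpha\ge1/5$, then (i) gives, a.s.,
\begin{equation}\label{incr}
\big|\,|u(t)|_2^2-|u(s)|_2^2-\cM(t)+\cM(s)\big|\le C(\omega)|t-s|^{1/2},\qquad s,t\le\tau .
\end{equation}
Fix $t$. The process $\cM(t+\cdot)-\cM(t)$ is a time-changed Brownian motion, possibly on an enlarged space. On $\{t<\tau\}$ its bracket at time $h$ is $4\sigma(t)^2h+o(h)$, because $\sigma$ is continuous. The law of the iterated logarithm and \eqref{incr} yield \eqref{LIL} a.s. on $\{t<\tau\}$. Fubini's theorem concludes the proof.
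\end{proof}

\begin{Proposition}\label{pr:nogo}
Let $Q\ne0$ and $\alpha\ge1/5$. Let $u$ be a $C^\alpha$ solution on $[0,\tau]$ with $\P(\tau>0)>0$.
\begin{itemize}
\item[(i)] A.s., the energy has infinite variation on every non-trivial subinterval of $[0,\tau]$.
\item[(ii)] There is no deterministic function $e$ such that a.s. $|u(t)|_2^2=e(t)$ for all $t\le\tau$.
\end{itemize}
\end{Proposition}
\begin{proof}
We may take $\alpha=1/5$. Let $Q\varphi=a\varphi$ with $a>0$ and $|\varphi|_2=1$. Since $a\varphi=\E[\langle W(1),\varphi\rangle W(1)]$, the field $\varphi$ is divergence free and of class $C^{2/3}$. Put $v=u-W$. Testing the equation with $\varphi_\ell$, $\ell=|t-s|\le1$, we get
\[
|\langle v(t)-v(s),\varphi\rangle|\le C(\omega)\big(\ell^{2/3}+|t-s|\ell^{-1/3}\big)=2C(\omega)|t-s|^{2/3}.
\]
The non-degenerate Brownian motion $\langle W,\varphi\rangle$ is $2/3$-H\"older continuous on no interval. Hence $\langle u,\varphi\rangle$ vanishes identically on no interval. Since $\sigma^2\ge a\langle u,\varphi\rangle^2$, the function $\sigma$ is a.s. positive on a dense open subset of $(0,\tau)$. A function of bounded variation is differentiable almost everywhere, so (i) follows from \eqref{LIL}.

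Suppose now that $e$ as in (ii) exists. By Fubini's theorem there is a deterministic $t$ such that the event $\{t<\tau,\ \sigma(t)>0,\ \eqref{LIL}\text{ holds}\}$ has positive probability. Hence there is a deterministic sequence $h_n\downarrow0$ with $h_n^{-1/2}|e(t+h_n)-e(t)|\to\infty$. By \eqref{incr}, $h_n^{-1/2}|\cM(t+h_n)-\cM(t)|\to\infty$ a.s. on that event. But these random variables are tight, because the corresponding brackets are bounded by $4\sup_{s\le\tau}\sigma(s)^2<\infty$. This is a contradiction.
\end{proof}

\section{The iteration step}\label{sec:step}

\subsection{The setting of the problem}

Fix $\alpha\in(0,1/3)$ and $\gamma\in(\alpha^*,1)$. Choose $\beta\in(\alpha,1/3)$ with $2\beta/(1-\beta)<\gamma$, and define the real number $N>0$ by $\beta=N/(3N+7)$. Then choose $\varepsilon>0$ so small that
\begin{equation}\label{eps}
(3N+7)\varepsilon\le1,\quad\alpha\big(1+(3N+7)\varepsilon\big)<\beta,\quad(2N+1)\varepsilon\le\min\{\gamma(1-\beta)-2\beta,\ \tfrac23-2\beta\}.
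\end{equation}
Let $K\ge3$. To a frequency $\Lambda\ge1$ and a size $\delta\in[K^{-1}\Lambda^{-2\beta},K]$ we associate
\[
\ell=\Lambda^{-1},\qquad\kappa=\Lambda^{-\varepsilon},\qquad\Gamma=\delta^{1/2}\Lambda,\qquad\delta'=\kappa^{2N}\delta,\qquad\Lambda'=\kappa^{-(3N+7)}\Lambda .
\]
The quantities $\kappa'$ and $\Gamma'$ are defined in the same way from $(\delta',\Lambda')$. Note that $\delta'/\delta=(\Lambda'/\Lambda)^{-2\beta}$. By \eqref{eps}, with constants depending on $K$,
\begin{equation}\label{param}
\Lambda^{-2/3}+\Gamma^{-\gamma}\lesssim\kappa\delta',\qquad\Lambda'\le\Lambda^2,\qquad\kappa'\Gamma'\ge\kappa^{-(2N+5)}\Gamma .
\end{equation}

All functions in this section are defined for $t\in(-\infty,t_*]$, for some $t_*\ge0$. Let $z$ be a continuous divergence free field which vanishes for $t\le0$. We consider the Euler--Reynolds system
\begin{equation}\label{ER}
\partial_tv+P\dv(u\otimes u+R)=0,\qquad\dv v=0,\qquad u=v+z,
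\end{equation}
in the sense of distributions. Here $v$, $\nabla v$ and the symmetric matrix $R$ are bounded and continuous. To a solution we associate
\begin{equation}\label{J}
J(t):=2\int_0^t\langle(u\otimes u+R)_\ell,\nabla z_\ell\rangle\ud s=2\int_0^t\langle\partial_sv_{\ell\ell},z\rangle\ud s .
\end{equation}

\begin{Proposition}\label{pr:step}
There are constants $c_*=c_*(d)\in(0,1)$ and $M=M(d,K)$ with the following property. For every $L\ge1$ there is $\Lambda_*$, independent of $t_*$, such that the following holds for $\Lambda\ge\Lambda_*$ and $\delta\in[K^{-1}\Lambda^{-2\beta},K]$. Let $(v,R)$ solve \eqref{ER} and let $\cE$ be a continuous function of time. Assume that
\begin{gather}
\|z\|_{2/3}\le L,\qquad\|v\|_0\le L,\qquad\|\nabla v\|_0\le\kappa\Gamma,\qquad\|R\|_0\le c_*\delta,\label{H1}\\
\delta\le\cE(t)-|v(t)|_2^2\le K\delta,\label{H2}\\
|(\cE+J)(t)-(\cE+J)(s)|\le L\Gamma^{-\gamma}\qquad\text{for }|t-s|\le1/\Gamma.\label{H3}
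\end{gather}
Then \eqref{ER} has a solution $(v',R')$, with the same $z$, such that
\begin{gather}
\|v'-v\|_0\le M\delta^{1/2},\qquad\|\nabla v'\|_0\le\kappa'\Gamma',\qquad\|R'\|_0\le c_*\delta',\label{C1}\\
\big|\cE(t)-|v'(t)|_2^2-2\delta'\big|\le\delta'/2,\qquad|v'(t)-v(t)|_*\lesssim\kappa\delta'.\label{C2}
\end{gather}
The value of $(v',R')$ at time $t$ is a Borel function of the restriction of $(z,v,R,\cE)$ to $(-\infty,t]$, and this function does not depend on $t_*$.
\end{Proposition}

\begin{Remark}
Implicit constants may depend on $d,\beta,\gamma,\varepsilon,K,L$, but not on $\Lambda$, $\delta$, $t_*$ or the data. The proof first replaces $R$, up to a very small error, by a sum $A$ of rank one matrices with disjoint supports. It then realizes $A$ as the mean stress of fast shear waves. One of these waves only serves to adjust the energy.
\end{Remark}

\subsection{Proof of Proposition \ref{pr:step}}

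We use Notation \ref{not:O}, and we increase $\Lambda_*$ finitely many times without further comment. In particular $\Gamma\ge1$. The proof uses two time scales and a fast frequency:
\[
\mu:=\kappa^2/\Gamma,\qquad\iota:=\kappa^3/\Gamma,\qquad\lambda:=\lceil\kappa^{-(2N+4)}\Lambda\rceil .
\]

\medskip
\emph{Step 1: mollification.}
Put $v^0=v_\ell$, $u^0=u_\ell$ and $R^0=(u\otimes u+R)_\ell-u_\ell\otimes u_\ell$. Then $\partial_tv^0+P\dv(u^0\otimes u^0+R^0)=0$. By \eqref{H1} and \eqref{param}, $\omega_v(\ell)+\omega_z(\ell)\lesssim\kappa\delta^{1/2}$. Hence \eqref{moll} and \eqref{param} give
\begin{equation}\label{step1}
u^0=O(1),\quad\nabla v^0=O(\Gamma),\quad\nabla z_\ell=O(\delta\Lambda),\quad R^0=O(\delta),\quad\|R^0\|_0\le2c_*\delta .
\end{equation}
They also give $\|v-v^0\|_0\lesssim\kappa\delta^{1/2}$ and $0\le|v|_2^2-|v^0|_2^2\lesssim\kappa^2\delta$. Note that $\delta\Lambda\lesssim\Gamma$.

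We mollify the energy target in time by setting
\[
\bar\cE(t):=\Gamma\int_{t-1/\Gamma}^t(\cE+J)(s)\ud s-J(t)-2\delta'.
\]
By \eqref{H3} and \eqref{param},
\begin{equation}\label{Ebar}
|\bar\cE-\cE+2\delta'|\lesssim\kappa\delta',\qquad\Big|\frac{\ud}{\ud t}(\bar\cE+J)\Big|\lesssim\delta\Gamma .
\end{equation}

\medskip
\emph{Step 2: directions and stripes.}
Let $\xi_1,\dots,\xi_{d^2}$ be the vectors $\mathbf e_i$ and $\mathbf e_i\pm\mathbf e_k$, $i<k$. For a symmetric matrix $S$, put $\mathcal L_j(S)=S_{ii}$ if $\xi_j=\mathbf e_i$, and $\mathcal L_j(S)=\pm S_{ik}/2$ if $\xi_j=\mathbf e_i\pm\mathbf e_k$. Then
\begin{equation}\label{dec}
\sum_{j\ge1}\mathcal L_j(S)\,\xi_j\otimes\xi_j=S,\qquad\sum_{j\ge1}\xi_j\otimes\xi_j=(2d-1)I,\qquad|\mathcal L_j(S)|\le|S| .
\end{equation}
We add the direction $\xi_0=\mathbf e_2$. For each $j\ge0$ we choose $k_j\in\Z^d\setminus\{0\}$ orthogonal to $\xi_j$.

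Let $\hat g_0,\dots,\hat g_{d^2}$ be smooth $1$-periodic functions with $\int_0^1\hat g_j^2=1$, whose supports are pairwise disjoint and avoid $\Z$. Let $\hat G_j$ be a periodic primitive of $\hat g_j^2-1$. We fix
\[
c_*:=\big(56\max_j\|\hat g_j\|_0^2\big)^{-1},
\]
and we set
\[
\psi(t,x):=t/\iota-\sin(2\pi x_1),\qquad g_j:=\hat g_j(\psi),\qquad G_j:=\hat G_j(\psi).
\]
These functions depend only on $(t,x_1)$, and $g_j$, $G_j$ are $O(1)$. The function $s\mapsto\int_0^1\hat g_0^2(s-\sin2\pi x_1)\ud x_1$ is continuous, periodic and positive. Therefore
\begin{equation}\label{glow}
\int_{\T^d}g_0^2(t,x)\ud x\ge c(d)>0\qquad\text{for all }t .
\end{equation}

The support of $g_j$ lies in the union of the disjoint stripes $\{m<\psi<m+1\}$, $m\in\Z$. On the $m$-th stripe, $(m-1)\iota<t<(m+2)\iota$. Let $U$ be a bounded divergence free field with $\nabla U=O(\Gamma)$. On the $m$-th stripe we define $\zeta_j[U]$ and $\theta_j[U]$ by solving, on the whole torus,
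\[
(\partial_t+U\cdot\nabla)\zeta=\zeta\cdot\nabla U,\qquad(\partial_t+U\cdot\nabla)\theta=0,\qquad\zeta=\xi_j\text{ and }\theta=k_j\cdot x\text{ at }t=(m-1)\iota .
\]
Then $\theta_j-k_j\cdot x$ is periodic. The gradient $\nu_j:=\nabla\theta_j$ solves $(\partial_t+U\cdot\nabla)\nu_j=-(\nabla U)^\top\nu_j$, so $\zeta_j\cdot\nu_j$ is transported. With Lemma \ref{lm:transport}(ii) we obtain
\begin{equation}\label{zeta}
\zeta_j\cdot\nu_j=0,\qquad\zeta_j-\xi_j=O(\kappa^3),\qquad\nu_j-k_j=O(\kappa^3).
\end{equation}
In particular $|\zeta_j|$ and $|\nu_j|$ are at least $1/2$, and $|\zeta_j|\le2$.

Suppose that $w=O(\rho)$ is divergence free, with $\rho\le\delta^{1/2}$. The difference $\zeta_j[U+w]-\zeta_j[U]$ solves a linear transport equation along $U+w$, with source $\zeta_j[U]\cdot\nabla w-w\cdot\nabla\zeta_j[U]$. The same lemma gives
\begin{equation}\label{zetadiff}
\zeta_j[U+w]-\zeta_j[U]=O(\iota\Lambda\rho)=O(\kappa^3\delta^{-1/2}\rho).
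\end{equation}

\medskip
\emph{Step 3: reduction of the stress.}
Let $n_0=\lceil2N+1\rceil$. For $0\le n\le n_0$ we construct a divergence free field $v^n$, a symmetric matrix $R^n$ and scalar functions $b_j^n$, $0\le j\le d^2$, where $b_0^n$ depends only on time. We write
\[
u^n=v^n+z_\ell,\qquad\zeta_j^n=\zeta_j[u^n],\qquad A^n=\sum_{j\ge0}g_j^2\,b_j^n\,\zeta_j^n\otimes\zeta_j^n .
\]
The required properties are
\begin{gather}
\partial_tv^n+P\dv(u^n\otimes u^n+A^n+R^n)=0,\label{N1}\\
R^n=O(\kappa^n\delta),\qquad v^n-v^0=O(\kappa\delta^{1/2}),\qquad b_j^n=O(\delta),\label{N2}\\
|v^n|_2^2+\int_{\T^d}\Tr A^n=\bar\cE\qquad\text{if }n\ge1.\label{N3}
\end{gather}
Note that \eqref{N2} implies $u^n=O(1)$ and $\nabla u^n=O(\Gamma)$. For $n=0$ we take the objects of Step 1 and $b_j^0=0$.

Suppose that level $n$ is constructed. Let $D_t$ and $X$ refer to $u^n$. We average the stress along past trajectories:
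\begin{align*}
\bar R(t,x)&:=\frac1\mu\int_{t-\mu}^tR^n(s,X(s;t,x))\ud s,\\
\bar S(t,x)&:=\int_{t-\mu}^t\Big(1-\frac{t-s}\mu\Big)R^n(s,X(s;t,x))\ud s .
\end{align*}
Since $D_tX(s;t,x)=0$, we have
\[
D_t\bar S=R^n-\bar R,\qquad\mu D_t\bar R=R^n(t,x)-R^n(t-\mu,X(t-\mu;t,x)).
\]
By Lemma \ref{lm:transport}(i), the three fields $\bar R$, $\mu D_t\bar R$ and $\bar S/\mu$ are $O(\kappa^n\delta)$. For $j\ge1$ we set
\[
y_j:=\mathcal L_j(\bar R)+4c_*\delta\,\mathbf 1_{\{n=0\}},\qquad b_j^{n+1}:=b_j^n+y_j .
\]
We also set
\[
S:=\bar S-\iota\sum_{j\ge1}G_j\,y_j\,\xi_j\otimes\xi_j,\qquad w:=P\dv S,\qquad v^{n+1}:=v^n+w .
\]
Then $S=O(\mu\kappa^n\delta)$. We have $\iota D_t\psi=1+O(\iota)$ and $\iota\le\iota/\mu=\kappa$, so that
\[
D_t(\iota G_jy_j)=(g_j^2-1)y_j+O(\kappa^{n+1}\delta).
\]
Together with \eqref{dec}, this gives
\begin{equation}\label{DtS}
D_tS=R^n-\sum_{j\ge1}g_j^2\,y_j\,\xi_j\otimes\xi_j+\text{const}\cdot I+E_1,
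\end{equation}
with $E_1=O(\kappa^{n+1}\delta)$ symmetric.

We now apply Lemma \ref{lm:lin}. Since $\mu\Gamma=\kappa^2$ and $\mu\delta\Lambda=\kappa^2\delta^{1/2}$, we find
\begin{equation}\label{wn}
w=\dv Y,\qquad Y=O(\kappa^{n+1}\delta^{1/2}/\Lambda),\qquad w=O(\kappa^{n+1}\delta^{1/2}),
\end{equation}
and the error $E$ of that lemma is $O(\kappa^{n+1}\delta)$. From \eqref{zetadiff} and \eqref{wn},
\begin{equation}\label{changes}
\zeta_j^{n+1}-\zeta_j^n=O(\kappa^{n+4}),\qquad|v^{n+1}|_2^2-|v^n|_2^2=-2\langle S,\nabla v^n\rangle+|w|_2^2=O(\kappa^{n+2}\delta).
\end{equation}

By \eqref{glow} and \eqref{zeta}, there is a unique function $b_0^{n+1}(t)$ for which \eqref{N3} holds at level $n+1$. We claim that
\[
y_0:=b_0^{n+1}-b_0^n=O(\kappa^n\delta).
\]
For $n=0$ this follows from \eqref{H2}, \eqref{Ebar}, \eqref{changes} and Step 1. For $n\ge1$, subtract the identities \eqref{N3} at levels $n$ and $n+1$. By \eqref{changes}, every term other than $y_0\int g_0^2|\zeta_0^{n+1}|^2$ is $O(\kappa^n\delta)$, and the claim follows.

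The matrix $g_0^2y_0\,\xi_0\otimes\xi_0$ is divergence free, because $\xi_0=\mathbf e_2$ and its coefficient depends only on $(t,x_1)$. Hence Lemma \ref{lm:lin}, \eqref{N1} and \eqref{DtS} show that \eqref{N1} holds at level $n+1$ with
\[
R^{n+1}:=\Big[A^n+\sum_{j\ge0}g_j^2\,y_j\,\xi_j\otimes\xi_j-A^{n+1}\Big]-E-E_1-w\otimes w .
\]
The bracket equals
\[
\sum_{j\ge0}g_j^2\Big(y_j\big(\xi_j\otimes\xi_j-\zeta_j^{n+1}\otimes\zeta_j^{n+1}\big)+b_j^n\big(\zeta_j^n\otimes\zeta_j^n-\zeta_j^{n+1}\otimes\zeta_j^{n+1}\big)\Big).
\]
It is $O(\kappa^{n+3}\delta)$ by \eqref{zeta} and \eqref{changes}. Thus $R^{n+1}=O(\kappa^{n+1}\delta)$, and the induction is complete. The number of steps does not depend on $\Lambda$, so neither do the constants.

\medskip
\emph{Step 4: the amplitudes.}
From now on $\bar v,\bar u,b_j,\zeta_j,A$ denote the objects of level $n_0$. We put $\theta_j=\theta_j[\bar u]$ and $D_t=\partial_t+\bar u\cdot\nabla$. Note that $R^{n_0}=O(\kappa\delta')$.

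For $j\ge1$, the first increment of $b_j$ lies in $[2c_*\delta,6c_*\delta]$ by \eqref{step1} and \eqref{dec}. The later increments are $O(\kappa\delta)$. Therefore
\begin{equation}\label{bj}
c_*\delta\le b_j\le7c_*\delta,\qquad j\ge1 .
\end{equation}
By the choice of $c_*$ it follows that $\sum_{j\ge1}\int g_j^2b_j|\zeta_j|^2\le\delta/2$. By Step 1, \eqref{Ebar} and \eqref{changes},
\[
\big|\,(\bar\cE-|\bar v|_2^2)-(\cE-|v|_2^2)\,\big|\lesssim\kappa\delta+\delta',
\]
and the left-hand side is at most $\delta/4$ for large $\Lambda$. So \eqref{N3} and \eqref{H2} give
\begin{equation}\label{b0}
\frac\delta4\le b_0\int_{\T^d}g_0^2|\zeta_0|^2\le(K+1)\delta .
\end{equation}

Next we show that
\begin{equation}\label{Dtb}
D_tb_j=O(\delta/\iota),\qquad j\ge0 .
\end{equation}
Let $j\ge1$. The increment $y_j$ of level $n$ has derivative $O(\delta/\mu)$ along $u^n$. Moreover $(\bar u-u^n)\cdot\nabla y_j=O(\delta\Gamma)$. This proves \eqref{Dtb} for $j\ge1$.

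For $j=0$ we differentiate \eqref{N3} in time. We use \eqref{J}, \eqref{N1} and the identity $\langle\bar u\otimes\bar u,\nabla\bar v\rangle=-\langle\bar u\otimes\bar u,\nabla z_\ell\rangle$ to get
\[
\frac{\ud}{\ud t}\big(J+|\bar v|_2^2\big)=2\langle u^0\otimes u^0-\bar u\otimes\bar u+R^0,\nabla z_\ell\rangle+2\langle A+R^{n_0},\nabla\bar v\rangle .
\]
By \eqref{step1} and \eqref{N2}, the right-hand side is $\lesssim\delta^{1/2}\cdot\delta\Lambda+\delta\Gamma\lesssim\delta\Gamma$ in absolute value. With \eqref{Ebar}, this yields $|\frac{\ud}{\ud t}(\bar\cE-|\bar v|_2^2)|\lesssim\delta\Gamma$.

For the other terms of \eqref{N3} we use $\frac{\ud}{\ud t}\int f=\int D_tf$, together with $D_tg_j=O(1/\iota)$ and $D_t\zeta_j=O(\Gamma)$. Thus $\int g_0^2|\zeta_0|^2$ has time derivative $\lesssim1/\iota$, and $\sum_{j\ge1}\int g_j^2b_j|\zeta_j|^2$ has time derivative $\lesssim\delta/\iota$. By \eqref{glow}, \eqref{Dtb} holds for $j=0$ as well.

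Consequently the amplitudes $a_j:=g_j\sqrt{2b_j}$ satisfy
\[
a_j=O(\delta^{1/2}),\qquad D_ta_j=O(\delta^{1/2}/\iota).
\]

\medskip
\emph{Step 5: the waves.}
Define the antisymmetric matrices
\[
B_j:=a_j|\nu_j|^{-2}(\zeta_j\otimes\nu_j-\nu_j\otimes\zeta_j).
\]
They satisfy $B_j\nu_j=a_j\zeta_j$, $B_j=O(\delta^{1/2})$ and $D_tB_j=O(\delta^{1/2}/\iota)$. We set
\[
w:=\dv\sum_{j\ge0}\frac{\sin(2\pi\lambda\theta_j)}{2\pi\lambda}B_j,\qquad v':=\bar v+w .
\]
The field $w$ is divergence free. It splits as $w=w_o+w_c$, where
\[
w_o=\sum_{j\ge0}a_j\zeta_j\cos(2\pi\lambda\theta_j),\qquad w_c=\sum_{j\ge0}\frac{\sin(2\pi\lambda\theta_j)}{2\pi\lambda}\dv B_j .
\]
Since the $g_j$ have disjoint supports,
\begin{equation}\label{ww}
w_o\otimes w_o=A+\sum_{j\ge0}g_j^2b_j\,\zeta_j\otimes\zeta_j\cos(4\pi\lambda\theta_j),\qquad\|w\otimes w-w_o\otimes w_o\|_0\lesssim\delta\Lambda/\lambda\le\kappa\delta'.
\end{equation}

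Consider the field
\[
f:=D_tw+w\cdot\nabla\bar u+\dv(w_o\otimes w_o-A),
\]
which has zero mean. Because $D_t\theta_j=0$ and $\zeta_j\cdot\nu_j=0$, the derivatives in this expression produce no term from the phases. So $f$ is a sum of sines and cosines of $2\pi\lambda\theta_j$ and $4\pi\lambda\theta_j$, with amplitudes
\[
D_t(a_j\zeta_j)+a_j\zeta_j\cdot\nabla\bar u,\qquad\frac{D_t\dv B_j+(\dv B_j)\cdot\nabla\bar u}{2\pi\lambda},\qquad\dv(g_j^2b_j\,\zeta_j\otimes\zeta_j).
\]
All three are $O(\delta^{1/2}/\iota)$. For the second, note that $D_t\dv B_j-\dv D_tB_j=O(\Gamma\Lambda\delta^{1/2})$. For the third, note that $\delta\Lambda=\delta^{1/2}\Gamma$. Lemma \ref{lm:osc} therefore gives $f=\dv Z$, with $Z$ symmetric and
\[
\|Z\|_0\lesssim\frac{\delta^{1/2}}{\iota\lambda}=\frac{\delta\Lambda}{\kappa^3\lambda}\le\kappa\delta'.
\]

Put $u'=v'+z$. By \eqref{N1}, the pair $(v',R')$ solves \eqref{ER} with
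\[
R':=R^{n_0}-Z-(w\otimes w-w_o\otimes w_o)-\big(u'\otimes u'-(\bar u+w)\otimes(\bar u+w)\big).
\]
The last term is $\lesssim\|z-z_\ell\|_0\lesssim\Lambda^{-2/3}\lesssim\kappa\delta'$. Hence $\|R'\|_0\lesssim\kappa\delta'$, and $\|R'\|_0\le c_*\delta'$ for large $\Lambda$.

\medskip
\emph{Step 6: the remaining estimates.}
By \eqref{glow}, \eqref{bj} and \eqref{b0}, $\|w_o\|_0\le C(d,K)\delta^{1/2}$. The other parts of $v'-v$, namely $v^0-v$, $\bar v-v^0$ and $w_c$, are $\lesssim\kappa\delta^{1/2}$. This gives the first bound in \eqref{C1}, with $M$ independent of $L$. Next,
\[
\|\nabla v'\|_0\lesssim\delta^{1/2}\lambda\lesssim\kappa^{-(2N+4)}\Gamma,
\]
and the second bound in \eqref{C1} follows from \eqref{param}.

We turn to the energy. Integration by parts gives $|\langle\bar v,w\rangle|\lesssim\Gamma\delta^{1/2}/\lambda\le\kappa\delta'$. By \eqref{ww} and Lemma \ref{lm:osc}, $\big||w|_2^2-\int\Tr A\big|\lesssim\kappa\delta'$. So \eqref{N3} yields $\big||v'|_2^2-\bar\cE\big|\lesssim\kappa\delta'$. The first bound in \eqref{C2} now follows from \eqref{Ebar}.

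By \eqref{wn} and Step 5, $v'-v^0$ is the divergence of a field of norm $\lesssim1/\Lambda$. Then \eqref{star} gives $|v'-v|_*\lesssim\Lambda^{-2/3}\lesssim\kappa\delta'$, which is the second bound in \eqref{C2}.

Finally, the construction consists of finitely many algebraic operations, spatial derivatives, Fourier multipliers, integrals over past times, and solutions of ordinary or transport equations over past times. The time derivatives which enter $R^{n+1}$ and $R'$ are given by explicit formulas of the same kind. This proves the last assertion of the proposition. \qed

\section{The prescribed energy problem}\label{sec:flex}

\subsection{Construction of solutions}

For $e_*>0$ we define
\[
T(e_*):=T\wedge\inf\{t\ge0:\|W(t)\|_0^2\ge c_*e_*/2\}.
\]
This stopping time is a.s. positive, and $\P(T(e_*)=T)\to1$ as $e_*\to\infty$.

\begin{Theorem}\label{th:flex}
Let $\alpha\in(0,1/3)$ and $e_*,\eta>0$. Let $e\ge e_*$ be an adapted process on $[0,T]$, with $e(0)$ deterministic, whose paths are H\"older continuous of some fixed order greater than $\alpha^*$.
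\begin{itemize}
\item[(i)] There are a stopping time $\tau$, with $0<\tau\le T(e_*)$ a.s. and $\P(\tau=T(e_*))\ge1-\eta$, and a $C^\alpha$ solution $u$ on $[0,\tau]$, such that
\[
|u(t)|_2^2=e(t)+2\int_0^t\langle u,\ud W\rangle+t\Tr Q,\qquad t\le\tau .
\]
In other words, $D=e-e(0)$.
\item[(ii)] If $\alpha<1/5$, there are also $\tau$ and $u$ as above such that $|u(t)|_2^2=e(t)$ for $t\le\tau$.
\end{itemize}
In both cases $u(0)$ is deterministic, and $u$ is bounded by a deterministic constant and continuous with values in $C^\alpha$.
\end{Theorem}

\begin{Remark}
\begin{enumerate}
\item If $e$ is deterministic, the theorem can be applied in the augmented filtration of $W$. The solutions are then probabilistically strong.
\item Take $e$ smooth, deterministic and strictly decreasing in (i). This gives the strict pathwise energy inequality of \cite{LLZ} for all $\alpha<1/3$ and $d\ge2$, under Hypothesis \ref{hyp} alone. Since $u$ is bounded, taking expectations gives the inequality considered in \cite{CZ}.
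\item Any adapted process starting from zero with the stated H\"older regularity is a defect: stop it when it reaches $-1$, and add $2$ to obtain $e$. By Theorem \ref{th:rigid}(i), the exponent $\alpha^*$ cannot be lowered.
\item The stopping time cannot be dispensed with in (ii). If the energy is a bounded deterministic function on $[0,T]$, the equation bounds $\langle W(T),\varphi\rangle$ by a constant for each smooth divergence free $\varphi$. This forces $Q=0$.
\end{enumerate}
\end{Remark}

\begin{proof}[Proof of Theorem \ref{th:flex}]
We treat the two cases together.

\medskip
\emph{Step 1: the data.}
Choose $\gamma\in(\alpha^*,1)$ smaller than the H\"older exponent of $e$. In case (ii) we have $\alpha^*<1/2$, and we also require $\gamma<1/2$. Let $\gamma_1=1/4$ in case (i) and $\gamma_1=\gamma$ in case (ii). The process
\[
\mathcal N(t):=\sup_{0\le r<s\le t}\Big(\frac{\|W(s)-W(r)\|_{2/3}}{(s-r)^{\gamma_1}}+\frac{|e(s)-e(r)|}{(s-r)^{\gamma}}\Big)
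\]
is adapted and continuous, and it starts from $0$. Put
\[
\tau_0:=T(e_*)\wedge\inf\{t:\mathcal N(t)\ge K_0\},
\]
with $K_0$ so large that $\P(\tau_0=T(e_*))\ge1-\eta/2$. Then $\tau_0>0$ a.s. On $[0,\tau_0]$, both $e$ and $\|W(t)\|_{2/3}$ are bounded by deterministic constants. We set $z=W$ for $t\ge0$, and $z=0$, $e=e(0)$ for $t\le0$.

Let $\delta_0=e_*/2$. Choose a deterministic $K\ge\max\{3,\delta_0,1/\delta_0\}$ such that $e\le K\delta_0$ up to time $\tau_0$. Take $\beta,N,\varepsilon$ as in Section \ref{sec:step}. Starting from a large deterministic $\Lambda_0$, we define
\[
(\delta_{q+1},\Lambda_{q+1}):=(\delta_q',\Lambda_q'),
\]
with the corresponding $\ell_q,\kappa_q,\Gamma_q$. Then $\delta_q=\delta_0(\Lambda_q/\Lambda_0)^{-2\beta}$ stays in the admissible range. We may assume that $\delta_{q+1}\le\delta_q/4$.

\medskip
\emph{Step 2: the iteration.}
We construct stopping times $\tau_0\ge\tau_1\ge\dots$ and adapted solutions $(v_q,R_q)$ of \eqref{ER} on $(-\infty,\tau_q]$. Write $\tilde v_q=(v_q)_{\ell_q\ell_q}$, and let $J_q$ be given by \eqref{J}. The energy targets are
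\[
\cE_q:=e-J_q\quad\text{in case (i)},\qquad\cE_q:=e-2\langle\tilde v_q,z\rangle-|z|_2^2\quad\text{in case (ii)}.
\]
The induction hypothesis is that, on $(-\infty,\tau_q]$,
\begin{equation}\label{ind}
\begin{gathered}
\|v_q\|_0\le M\sum_{r<q}\delta_r^{1/2},\qquad\|\nabla v_q\|_0\le\kappa_q\Gamma_q,\qquad\|R_q\|_0\le c_*\delta_q,\\
\delta_q\le\cE_q-|v_q|_2^2\le K\delta_q .
\end{gathered}
\end{equation}
It holds for $v_0=0$ and $R_0=-z\otimes z$, because $J_0=0$ and $\|z\|_0^2\le c_*\delta_0$. Note that \eqref{ind} bounds $\|v_q\|_0$ by $2M\delta_0^{1/2}$.

Let us check \eqref{H3}. In case (i) it is immediate, since $\cE_q+J_q=e$. In case (ii), \eqref{J} shows that the increment of $2\langle\tilde v_q,z\rangle-J_q$ between times $s<t$ equals
\[
2\langle\tilde v_q(s),z(t)-z(s)\rangle+2\int_s^t\langle\partial_r\tilde v_q(r),z(t)-z(r)\rangle\ud r .
\]
By \eqref{ER}, $|\langle\partial_r\tilde v_q,\varphi\rangle|\lesssim\Lambda_q^{1/3}\|\varphi\|_{2/3}\lesssim\Gamma_q\|\varphi\|_{2/3}$ for divergence free $\varphi$. So this increment is $\lesssim\Gamma_q^{-\gamma}$ when $t-s\le1/\Gamma_q$. The same is true of the increments of $e$ and $|z|_2^2$. Thus \eqref{H1}--\eqref{H3} hold with a deterministic constant $L$ that depends neither on $q$ nor on $\Lambda_0$. We require $\Lambda_0\ge\Lambda_*$.

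We apply Proposition \ref{pr:step} pathwise with $t_*=\tau_q$, and obtain $(v_{q+1},R_{q+1})$ on $(-\infty,\tau_q]$. By the last assertion of the proposition, this pair stopped at $\tau_q$ is adapted, and it is deterministic for $t\le0$. Define
\[
\tau_{q+1}:=\tau_q\wedge\inf\{t\in[0,\tau_q]:|\cE_{q+1}(t)-\cE_q(t)|\ge\delta_{q+1}/2\}.
\]
Since $\cE_{q+1}=\cE_q=e(0)$ for $t\le0$, we have $\tau_{q+1}>0$ a.s. By \eqref{C2},
\[
\delta_{q+1}\le\cE_{q+1}-|v_{q+1}|_2^2\le3\delta_{q+1}\qquad\text{up to time }\tau_{q+1}.
\]
Together with \eqref{C1}, this is \eqref{ind} at level $q+1$.

\medskip
\emph{Step 3: the lifetime.}
Let $f_q=\tilde v_{q+1}-\tilde v_q$. By \eqref{star}, \eqref{param} and \eqref{C2}, we have $|f_q(t)|_*\lesssim\kappa_q\delta_{q+1}$ for $t\le\tau_q$. Hence $2|\langle f_q,z\rangle|\le\delta_{q+1}/4$ if $\Lambda_0$ is large. In case (ii) this gives $\tau_{q+1}=\tau_q$.

In case (i), $\tilde v_q$ is $C^1$ in time with values in $L^2$. Integrating by parts in \eqref{J}, we get
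\begin{equation}\label{Jito}
J_q(t)=2\langle\tilde v_q(t),W(t)\rangle-2\int_0^t\langle\tilde v_q,\ud W\rangle,\qquad0\le t\le\tau_q,
\end{equation}
and likewise for $J_{q+1}$ on the same interval. By Doob's inequality and \eqref{Qstar},
\[
\P(\tau_{q+1}<\tau_q)\le\P\Big(\sup_{t\le\tau_q}\Big|\int_0^t\langle f_q,\ud W\rangle\Big|\ge\frac{\delta_{q+1}}8\Big)\lesssim T\kappa_q^2 .
\]
For $\Lambda_0$ large, the sum of these probabilities over $q$ is at most $\eta/2$.

Let $\tau=\inf_q\tau_q$. It is a stopping time, and $\P(\tau=T(e_*))\ge1-\eta$. By the Borel--Cantelli lemma the sequence $(\tau_q)$ is a.s. eventually constant. Hence $\tau>0$ a.s.

\medskip
\emph{Step 4: passage to the limit.}
Interpolating in \eqref{C1} gives, on $(-\infty,\tau]$,
\[
\|v_{q+1}-v_q\|_\alpha\lesssim\delta_q^{1/2}\Lambda_{q+1}^\alpha=\delta_0^{1/2}\Lambda_0^\beta\,\Lambda_q^{\alpha(1+(3N+7)\varepsilon)-\beta}.
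\]
This is summable by \eqref{eps}. Hence $v_q$ converges to some $v$ in $C([0,\tau];C^\alpha)$, while $R_q\to0$ uniformly. Therefore $u=v+W$ is a bounded $C^\alpha$ solution on $[0,\tau]$, with $u(0)$ deterministic. Moreover $\tilde v_q\to v$ and $\cE_q\to|v|_2^2$ uniformly on $[0,\tau]$.

In case (ii) we obtain $|v|_2^2=e-2\langle v,W\rangle-|W|_2^2$, that is, $|u|_2^2=e$. In case (i), \eqref{Jito} gives
\[
|v(t)|_2^2+2\langle v(t),W(t)\rangle=e(t)+2\int_0^t\langle v,\ud W\rangle .
\]
It remains to add the identity $|W(t)|_2^2=2\int_0^t\langle W,\ud W\rangle+t\Tr Q$.
\end{proof}

\subsection{The critical exponent}

\begin{Corollary}\label{cor:threshold}
Let $d\ge2$, let $W$ satisfy Hypothesis \ref{hyp} with $Q\ne0$, and let $\alpha\in(0,1)$. The following statements are equivalent. In each of (b)--(d), the solution is defined up to some a.s. positive stopping time.
\begin{itemize}
\item[(a)] $\alpha<1/5$.
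\item[(b)] Every smooth function $e:[0,T]\to(0,\infty)$ is the energy of a $C^\alpha$ solution of \eqref{SE}.
\item[(c)] Some $C^\alpha$ solution of \eqref{SE} has deterministic energy.
\item[(d)] Some $C^\alpha$ solution of \eqref{SE} has non-increasing energy.
\end{itemize}
\end{Corollary}
\begin{proof}
Theorem \ref{th:flex}(ii), with $e_*=\min e$, shows that (a) implies (b). Taking $e$ constant, (b) implies (c) and (d). If $\alpha\ge1/5$, both (c) and (d) are excluded by Proposition \ref{pr:nogo}.
\end{proof}

\end{document}
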